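\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\mul}{\mu^{\mathrm{line}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{\textbf{A removal lemma for combinatorial lines}}
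\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\parskip 7pt
\parindent 0pt

\begin{abstract}
We prove a common strengthening of the Density Hales-Jewett Theorem
and the simplex removal lemma:
\begin{thm*}
For any $k\geq 2$ and $\eps>0$ there is some $\delta>0$ with the
following property. Let $A_1,\ldots,A_k\subseteq[k]^n$, and suppose
that a random combinatorial line $\ell$ with up to about $\sqrt n$
wildcards satisfies $\ell(j)\in A_j$ for all $j$ with probability at
most $\delta$. Then there is a set $R$ of $\lfloor\delta\sqrt
n\rfloor$ coordinates such that, after at most $\eps k^n$ words are
deleted, no such line has all its wildcards in $R$.
\end{thm*}

The result is optimal in two respects. The order $\sqrt n$ cannot be
increased, and the density of lines that can be tolerated at each
scale is the same as the density of simplices tolerated by the simplex
removal lemma, up to a factor $\eps$ and a rescaling of $\eps$. The
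proof develops Austin's relative independence theorem for partially
insensitive $\sigma$-algebras. We replace his strong stationarity by
an explicit nested sequence of random subcubes. The structure is then
visible on large coordinate subcubes of $[k]^n$, where it controls
every line.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix $k\geq2$. A \textbf{line} in $[k]^n$ is a word
$\ell\in([k]\cup\{*\})^n$. Its \textbf{wildcard set} $W(\ell)$ is the
set of positions of $*$, and its $j^{\mathrm{th}}$ point
$\ell(j)\in[k]^n$ is obtained by substituting $j$ for $*$. We allow
$W(\ell)$ to be empty, and then call $\ell$ \textbf{degenerate}. Given
a tuple $\bA=(A_1,\ldots,A_k)$ of subsets of $[k]^n$, a line is
\textbf{transversal} if $\ell(j)\in A_j$ for every $j$.

This paper asks whether a tuple with few transversal lines must be
close to a tuple with none. To count lines, for $0\leq s\leq1$ let
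$\lambda_s$ be the law of a line whose coordinates are independent,
equal to $*$ with probability $s/\sqrt n$, and otherwise uniform in
$[k]$. Put
\[T_s(\bA):=\lambda_s\{\ell:\ \ell\hbox{ is transversal}\},\qquad
T(\bA):=\int_0^1T_s(\bA)\,\dd s.\]
This is the natural range of scales, because the letter frequencies of
typical words fluctuate by $O(\sqrt n)$, so a line through typical
words has $O(\sqrt n)$ wildcards.

To measure closeness, for $R\subseteq[n]$ put
\[\cost(\bA,R):=\min\ k^{-n}\sum_{j=1}^k|A_j\setminus A'_j|,\]
where the minimum is over all $A_j'\subseteq A_j$ such that no line
with $W(\ell)\subseteq R$ is transversal for $(A'_1,\ldots,A'_k)$. We
write $R\sim\Bin(\beta)$ if $R$ contains each element of $[n]$
independently with probability $\beta$.

\begin{thm}[Removal lemma for lines]\label{thm:main}
For any $\eps>0$ there is some $\delta>0$, independent of $n$, such
that
\[T(\bA)\leq\delta\quad\Longrightarrow\quad
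\sfE_{R\sim\Bin(\delta/\sqrt n)}\,\cost(\bA,R)\leq\eps.\]
\end{thm}

Since $|R|\geq\lfloor\delta\sqrt n\rfloor$ with probability at least
$1/2$, some $R$ of that size has cost at most $2\eps$. This gives the
statement in the abstract.

The Density Hales-Jewett Theorem of Furstenberg and
Katznelson~\cite{FurKat91} is what one learns from
Theorem~\ref{thm:main} by looking only at degenerate lines. If $A$
contains no nondegenerate line and $\bA=(A,\ldots,A)$, then
$T(\bA)\leq\int_0^1(1-s/\sqrt n)^n\,\dd s\leq n^{-1/2}$. Each word of
$A$ is a degenerate transversal line, so $\cost(\bA,R)\geq k^{-n}|A|$
for every $R$. Hence $|A|\leq\eps k^n$ once $n\geq\delta^{-2}$.

The model for Theorem~\ref{thm:main} is the following result. In this
paper a \textbf{hypergraph} has $k$ vertex classes of a common size
$N$, and its edges are $(k-1)$-sets meeting each class at most once.
An edge has \textbf{type} $j$ if it misses the $j^{\mathrm{th}}$
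class. A \textbf{simplex} is a choice of one vertex from each class
all of whose $(k-1)$-subsets are edges. Call $(\eps,\gamma)\in(0,1]^2$
\textbf{admissible} if, for every $N$, any hypergraph with at most
$\gamma N^k$ simplices can be made simplex-free by deleting at most
$\eps N^{k-1}$ edges. The \textbf{simplex removal lemma} states that
every $\eps\in(0,1]$ belongs to an admissible pair. It is due to Ruzsa
and Szemer\'edi~\cite{RuzSze78} when $k=3$, and in general to
Gowers~\cite{Gow07} and to Nagle, R\"odl, Schacht and
Skokan~\cite{NagRodSch06,RodSko06}.

We will deduce Theorem~\ref{thm:main} from a more precise statement,
which transfers any bound for simplices to lines.

\begin{thm}[Transference of constants]\label{thm:const}
If $(\eps,\gamma)$ is admissible then there is some $\delta>0$,
independent of $n$, such that
\[\Leb\{s\in[0,1]:\ T_s(\bA)>\eps\gamma\}\leq\delta
\quad\Longrightarrow\quad
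\sfE_{R\sim\Bin(\delta/\sqrt n)}\,\cost(\bA,R)\leq4k\eps.\]
\end{thm}

Neither the restriction to $R$ nor the appearance of $\gamma$ can be
avoided.

\begin{thm}[Optimality]\label{thm:opt}
\emph{(a)} For any $\theta>0$ there is some $C$ such that for all
large $n$ some tuple $\bA$ has the following two properties. Every
probability measure on lines that is invariant under permutations of
$[n]$ gives mass at most $\theta$ to the transversal lines; and
$\cost(\bA,R)\geq1/(3k)$ for every $R$ with $|R|\geq C\sqrt n$.

\emph{(b)} Suppose that $\eps,\gamma,\delta\in(0,1]$ are such that,
for all $n$ and $\bA$,
\[\Leb\{s:\ T_s(\bA)>\gamma\}\leq\delta\quad\Longrightarrow\quad
\sfE_{R\sim\Bin(\delta/\sqrt n)}\,\cost(\bA,R)\leq\eps.\]
Then any hypergraph with fewer than $\gamma N^k$ simplices can be made
simplex-free by deleting at most $(k+2)\eps N^{k-1}$ edges.
\end{thm}

Part (a) shows in particular that the most obvious candidate for a
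removal lemma, with $R=[n]$, is false for every permutation-invariant
notion of a random line. Part (b) shows that Theorem~\ref{thm:main}
contains the simplex removal lemma.

Solymosi~\cite{Sol04} showed how simplex removal implies the
multidimensional Szemer\'edi Theorem, and Gowers' opening proposal for
the first Polymath project~\cite{Gow09} was to find an analogous
removal argument for lines in $[3]^n$. The difficulty is that the
relevant graph, in which disjoint sets are joined, is extremely
sparse. The proof that Polymath eventually published~\cite{Pol12} uses
a density increment instead, as does the shorter proof of Dodos,
Kanellopoulos and Tyros~\cite{DodKanTyr14}. For pairs of disjoint sets
of a fixed size $pn$ with $p<1/2$, a removal lemma was later proved by
Friedgut and Regev~\cite{FriReg18}. Their setting corresponds to $k=2$
with linearly many wildcards, and there no restriction to $R$ is
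needed.

The closest earlier work is that of Austin~\cite{Aus11}, who deduces
the Density Hales-Jewett Theorem from a version of Tao's infinitary
removal lemma~\cite{Tao07}. His removal statement concerns null sets
for a limiting process. That process is reached through repeated
applications of the Carlson-Simpson Theorem, which select subspaces of
$[k]^n$ of very small dimension, and so it does not provide a way of
repairing the original sets.

We take from~\cite{Aus11} the plan of proving that partially
insensitive $\sigma$-algebras are relatively independent, and the use
of letter replacement to do so, which Austin credits to Polymath. The
device of planting a randomly biased word on a few random coordinates
is from~\cite{Pol12}. Proposition~\ref{prop:inf} below is a form of
Tao's lemma, and our use of an ultrafilter to keep all possible
witnesses in play at once is in the spirit of Elek and
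Szegedy~\cite{EleSze12}.

The new ingredient is the sequence of random subcubes in
Section~\ref{sec:tower}, whose relative sizes are log-uniform. Around
a single random word it produces $2^k-1$ different random lines that
all have nearly the same law. This does the work of stationarity
without any Ramsey theory, and each step loses only a constant factor
in dimension. It is this that lets us return to $[k]^n$ at the end.

We should say what is not achieved. We do not address Bergelson's
polynomial version of the Density Hales-Jewett Theorem~\cite{Ber96}.
The number $\delta$ is obtained by compactness, so we also give no new
bound in the Density Hales-Jewett Theorem itself; for $k=3$ much
stronger quantitative information is available from Bhangale, Khot,
Liu and Minzer~\cite{BKLM24}.

\section{Some background from combinatorics}

A \textbf{face} is a nonempty subset $e\subseteq[k]$. An
\textbf{up-set} is a family of faces, possibly empty, that is closed
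under passing to supersets.

Following~\cite{Pol12,Aus11}, a function $\phi$ on $[k]^n$ is
\textbf{$e$-insensitive on $R$} if its value is unchanged whenever a
letter from $e$, at a coordinate in $R$, is replaced by another letter
from $e$. When $e$ is a singleton this is no restriction. The
definition is useful because
\begin{equation}\label{eq:insens}
W(\ell)\subseteq R\quad\Longrightarrow\quad
\phi(\ell(i))=\phi(\ell(j))\quad\hbox{for all }i,j\in e.
\end{equation}

Given $R$, each $y\in[k]^{[n]\setminus R}$ determines a
\textbf{section} $\{x:\ x|_{[n]\setminus R}=y\}$. Let $c(R,y)$ be
$k^{-|R|}$ times the least number of deletions from $A_1,\ldots,A_k$
that destroy all the transversal lines in this section. Deleting all
of $A_1$ shows that $c(R,y)\leq1$. A line with wildcards in $R$ lies
in a single section, so
\begin{equation}\label{eq:sections}
\cost(\bA,R)=k^{|R|-n}\sum_y c(R,y).
\end{equation}
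Clearly $\cost(\bA,R)$ is nondecreasing in $R$. Its expectation under
$\Bin(\beta)$ is therefore nondecreasing in $\beta$.

\section{Some background from probability}

Distances between probability measures are always in total variation,
normalized to lie in $[0,1]$.

\begin{lem}\label{lem:tv}
If $P$ and $Q$ are probability vectors on a finite set and
$|P(a)-Q(a)|\leq\theta Q(a)/\sqrt n$ for all $a$, then $P^{\otimes n}$
and $Q^{\otimes n}$ are within distance $\theta$.
\end{lem}

\textbf{Proof}\quad The relative entropy of $P$ with respect to $Q$ is
at most $\sum_a(P(a)-Q(a))^2/Q(a)\leq\theta^2/n$. It is additive under
products, so Pinsker's inequality applies. \qed

We will use two standard properties of conditional independence.
Suppose that $\sigma$-algebras $\mathcal A$ and $\mathcal B$ are
relatively independent over $\mathcal C$. Then
$\sfE(f\,|\,\mathcal B\vee\mathcal C)=\sfE(f\,|\,\mathcal C)$ for
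bounded $(\mathcal A\vee\mathcal C)$-measurable $f$. Also, $\mathcal
A$ and $\mathcal B$ remain relatively independent over $\mathcal
C\vee\mathcal A'\vee\mathcal B'$ for any $\mathcal A'\leq\mathcal A$
and $\mathcal B'\leq\mathcal B$.

Spaces $\{0,1\}^I$ carry the product $\sigma$-algebra, even when $I$
is uncountable. Thus every measurable set or function depends on
countably many coordinates. A \textbf{cylinder} set or function is one
that depends on finitely many. We fix a nonprincipal ultrafilter $\U$
on $\bbN$. Any sequence of probability measures on $\{0,1\}^I$ has a
limit along $\U$, obtained by taking limits on cylinder sets and
applying Kolmogorov's extension theorem.

\section{Nested random subcubes}\label{sec:tower}

Fix $n\geq1$ and $0<\eta\leq1/2$. Put $\rho_0:=\eta/\sqrt n$, and
$\eta_t:=\eta/t$ for $t\geq1$. Let $\Delta$ be the simplex of
probability vectors on $[k]$. Choose the following \textbf{parameters}
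independently:
\begin{itemize}
\item $p_0,p_1,\ldots$, each uniform in $\Delta$;
\item $\rho_1,\rho_2,\ldots$, where $\log\rho_t$ is uniform in the
interval $[\log\eta_t-\eta_t^{-1},\,\log\eta_t]$.
\end{itemize}
Their joint law does not depend on $n$.

Given the parameters, let $R_0\sim\Bin(\rho_0)$, and for $t\geq1$
obtain $R_t$ by keeping each element of $R_{t-1}$ independently with
probability $\rho_t$. Almost surely $R_t$ is eventually empty. Now
choose the letters of a word $x\in[k]^n$ independently: uniformly
outside $R_0$, and with law $p_t$ on $R_t\setminus R_{t+1}$.

Given the parameters, the $n$ coordinates of this experiment are
i.i.d. A coordinate lies in $R_t$ with probability $\sigma_t/\sqrt n$,
where
\[\sigma_t:=\eta\rho_1\rho_2\cdots\rho_t.\]
Conditionally on this event its letter has law
\[q_t:=\sum_{r\geq t}\rho_{t+1}\cdots\rho_r(1-\rho_{r+1})\,p_r.\]
Note that $q_t\geq p_t/2$ entrywise, and that $q_t$ is independent of
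$(\rho_1,\ldots,\rho_t,p_0,\ldots,p_{t-1})$.

\begin{dfn}[Lines at depth $t$]
For a face $e$ and $t\geq1$, let $\ell_t^e$ be the line obtained from
$x$ by writing $*$ at every coordinate of $R_t$ whose letter lies in
$e$. We abbreviate $\ell_t^{[k]}$ to $\ell_t$.
\end{dfn}

These lines sit very differently relative to $x$, but once $R_t$ and
$x$ are forgotten they are almost indistinguishable.

\begin{lem}\label{lem:same}
For any faces $e,e'$ and any $t\geq1$, the laws of
$(R_0,\ldots,R_{t-1},\ell_t^e)$ and $(R_0,\ldots,R_{t-1},\ell_t^{e'})$
are within distance $4k\eta_t$.
\end{lem}

\textbf{Proof}\quad Given the parameters, a coordinate of $R_{t-1}$ is
a wildcard of $\ell^e_t$ with probability $s:=\rho_tq_t(e)$. If it is
not, then its letter has law
\[P:=\frac{(1-\rho_t)\,p_{t-1}+\rho_t\,q_t1_{[k]\setminus e}}{1-s}.\]
The conditional law of $(R_0,\ldots,R_{t-1},\ell_t^e)$ is a function,
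the same for every $e$, of the pair $(s,P)$ and of
$(\rho_1,\ldots,\rho_{t-1},p_0,\ldots,p_{t-2})$. This last tuple is
independent of $(s,P)$. It therefore suffices to show that the law of
$(s,P)$ is within $2k\eta_t$ of the law of $(\rho_t,p_{t-1})$.

Given $\rho_t$ and $q_t$, the vector $P$ is uniform on a scaled copy
of $\Delta$ inside $\Delta$, with ratio
$(1-\rho_t)/(1-s)\geq1-\eta_t$. Its conditional law is thus within
$1-(1-\eta_t)^{k-1}\leq k\eta_t$ of the uniform law on $\Delta$.

Given $q_t$, the variable $\log s$ is the translate of $\log\rho_t$ by
$\log q_t(e)$, and $\log\rho_t$ is uniform on an interval of length
$\eta_t^{-1}$. So, choosing any $i\in e$, the laws of $s$ and $\rho_t$
are within
\[\eta_t\,\sfE\big(-\log q_t(e)\big)
\leq\eta_t\big(\log2+\sfE(-\log p_t(i))\big)
=\eta_t\Big(\log2+\sum_{r=1}^{k-1}\frac1r\Big)\leq k\eta_t.\]
Adding the two errors completes the proof. \qed

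\begin{lem}\label{lem:count}
For any $\bA$ and $t\geq1$, the line $\ell_t$ is transversal with
probability at most $\sfE\,T_{\sigma_t}(\bA)+2k\eta$.
\end{lem}

\textbf{Proof}\quad Condition on the parameters and compare one
coordinate of $\ell_t$ with one coordinate under $\lambda_{\sigma_t}$.
Both equal $*$ with probability $\sigma_t/\sqrt n$. Under both, the
probability of any given letter lies between $(1-\rho_0)/k\geq1/(2k)$
and $(1-\rho_0)/k+\rho_0$. Now apply Lemma~\ref{lem:tv} with
$\theta=2k\eta$. \qed

\section{Partially insensitive labels and their laws}\label{sec:labels}

In this section and the next we fix $\eta$ and an arbitrary sequence
of tuples $\bA^m$ in cubes $[k]^{n_m}$, $m\geq1$. We run the
experiment of Section~\ref{sec:tower} in each of these cubes, usually
omitting $m$ from the notation.

\begin{dfn}[Labels]
An \textbf{$e$-label of depth $t$} is a sequence
$\phi=(\phi_m)_{m\geq1}$ of $\{0,1\}$-valued functions
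$\phi_m(R_0,\ldots,R_t,x)$, defined for all $[n_m]\supseteq
R_0\supseteq\cdots\supseteq R_t$ and $x\in[k]^{n_m}$, each of which is
$e$-insensitive on $R_t$ as a function of $x$. We write $\calL_e$ for
the set of all $e$-labels of all depths $t\geq0$.
\end{dfn}

The depth of a label does not depend on $m$, but no other uniformity
is required. For example, $a_j:=(1_{A_j^m})_m$ is a $\{j\}$-label of
depth $0$.

Form the space
\[Y:=\prod_e\{0,1\}^{\calL_e},\]
and let $\xi_e$ be the projection onto its $e^{\mathrm{th}}$ factor.
For an up-set $\I$ let $\Phi_\I$ be the $\sigma$-algebra generated by
the $\xi_e$ with $e\in\I$. We abbreviate
\[\Phi_e:=\Phi_{\{e':\ e'\supseteq e\}},\qquad
\Phi^-_e:=\Phi_{\{e':\ e'\supsetneq e\}}.\]
Let $B_j\in\Phi_{\{j\}}$ be the cylinder set on which the coordinate
indexed by $(\{j\},a_j)$ equals $1$.

Given $m$ and the sets $R_0,R_1,\ldots$, each word $x$ defines a point
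$\xi(x)\in Y$, by evaluating every label at $x$. Each line $\ell$
defines a point $\xi(\ell)\in Y$, by evaluating every $e$-label at
$\ell(\min e)$. If $W(\ell)\subseteq R_t$ and we consider only labels
of depth at most $t$, then by~(\ref{eq:insens}) we may replace $\min
e$ by any element of $e$.

\begin{dfn}[Point law and line law]
The \textbf{point law} and the \textbf{line law} are the probability
measures on $Y$ given by
\[\mu^\circ:=\lim_{m\to\U}\mathrm{Law}(\xi(x)),\qquad
\mul:=\lim_{t\to\U}\ \lim_{m\to\U}\mathrm{Law}(\xi(\ell_t)).\]
\end{dfn}

\begin{lem}\label{lem:marg}
For any face $e$, the line law is unchanged if $\ell_t$ is replaced by
$\ell_t^e$ in its definition. Moreover $\mul$ and $\mu^\circ$ agree on
$\Phi_e$.
\end{lem}

\textbf{Proof}\quad Let $g$ be a cylinder function. Once $t$ exceeds
the depths of the labels on which it depends, $g(\xi(\ell^e_t))$ is a
function of $(R_0,\ldots,R_{t-1},\ell^e_t)$, and this function is the
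same for every $e$. The first assertion now follows from
Lemma~\ref{lem:same}, whose bound is uniform in $n$ and tends to $0$
as $t\to\infty$.

Suppose also that $g$ is $\Phi_e$-measurable, and pick $j\in e$. All
the labels on which $g$ depends may be evaluated at $\ell_t^e(j)$.
That word differs from $x$ only by changes within $e$ at coordinates
of $R_t$, which these labels ignore. Hence
\begin{equation}\label{eq:agree}
g(\xi(\ell^e_t))=g(\xi(x)),
\end{equation}
and the second assertion follows. \qed

\section{The structure of the line law}

The following is our counterpart of the main structural theorem
of~\cite{Aus11}.

\begin{thm}\label{thm:struct}
Let $e$ be a face and let $\I$ be an up-set that does not contain $e$.
Then $\Phi_e$ and $\Phi_\I$ are relatively independent over $\Phi_e^-$
under $\mul$.
\end{thm}

\textbf{Proof}\quad No member of $\I$ is a subset of $e$, so we may
enlarge $\I$ to $\{e':\ e'\not\subseteq e\}$. Then
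$\Phi_e^-\leq\Phi_\I$. Let $g$ be bounded and $\Phi_e$-measurable with
$\sfE_{\mul}(g\,|\,\Phi^-_e)=0$. It suffices to show that $\int
gh\,\dd\mul=0$ whenever
\[h=\prod_{e'\in\I}h_{e'},\]
where each $h_{e'}$ is the indicator of a cylinder set depending only
on $\xi_{e'}$, since the sets with such indicators form a $\pi$-system
that generates $\Phi_\I$.

Let $\theta>0$, and choose a $\Phi_e$-measurable cylinder function
$g_0$ with $\|g-g_0\|_{L^1(\mul)}\leq\theta$. Let $t$ exceed the
depths of all the labels appearing in $g_0$ and $h$.

For each $e'\in\I$ choose a letter $i=i(e')\in e'\setminus e$. Because
$i\in e'$, we have
\[h_{e'}(\xi(\ell^e_t))=h_{e'}\big(\xi(\ell^e_t(i))\big).\]
The word $\ell_t^e(i)$ is obtained from $x$ by writing $i$ at every
coordinate of $R_t$ whose letter lies in $e\cup\{i\}$. The right-hand
side, regarded for each $m$ as a function of $(R_0,\ldots,R_t,x)$, is
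therefore an $(e\cup\{i\})$-label of depth $t$. It is thus one of the
coordinates of $\xi(x)$, and because $i\notin e$ that coordinate is
$\Phi_e^-$-measurable. Multiplying over $e'$ gives a
$\Phi_e^-$-measurable cylinder function $h^t:Y\to\{0,1\}$ such that
\[h(\xi(\ell^e_t))=h^t(\xi(x))\quad\hbox{for every }m.\]

By~(\ref{eq:agree}) and Lemma~\ref{lem:marg},
\[\lim_{m\to\U}\sfE\big((g_0h)(\xi(\ell^e_t))\big)
=\int g_0h^t\,\dd\mu^\circ=\int g_0h^t\,\dd\mul.\]
The last integral has modulus at most $\theta$, because $\int
gh^t\,\dd\mul=0$. Letting $t\to\U$ and using Lemma~\ref{lem:marg}
again gives $|\int g_0h\,\dd\mul|\leq\theta$. Hence $|\int
gh\,\dd\mul|\leq2\theta$, and $\theta$ was arbitrary. \qed

\textbf{Remark}\quad In~\cite{Aus11} the function playing the role of
$h^t$ lives on an extension of the process, and satedness is needed to
bring it back. Here it is already a product of coordinates of $Y$,
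since all labels of all depths were included from the start. \fin

\section{The removal lemma for lines}

We first turn a null intersection in $Y$ into an empty one. The next
proposition and its proof are an adaptation of Tao's uniform
intersection property~\cite{Tao07}. It matters for us that the new
sets are cylinders and that their intersection is literally empty.

\begin{prop}[Infinitary removal lemma]\label{prop:inf}
Let $\J_1,\ldots,\J_K$ be up-sets, and let $E_a\in\Phi_{\J_a}$ satisfy
$\mul(\bigcap_aE_a)=0$. For any $\theta>0$ there are cylinder sets
$C_a\in\Phi_{\J_a}$ such that
\[\bigcap_aC_a=\emptyset\qquad\hbox{and}\qquad
\sum_a\mul(E_a\setminus C_a)<\theta.\]
\end{prop}

\textbf{Proof}\quad We use induction on the size of
$\I:=\bigcup_a\J_a$, for all $K$ at once. If $\I=\emptyset$ then every
$E_a$ is $\emptyset$ or $Y$, and we take $C_a=E_a$.

Otherwise let $e$ be a minimal member of $\I$. Then
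$\I':=\I\setminus\{e\}$ and $\J'_a:=\J_a\setminus\{e\}$ are up-sets.
Call $a$ \emph{active} if $e\in\J_a$, so that at least one index is
active. Choose a refining sequence $\calP_1,\calP_2,\ldots$ of finite
partitions into cylinder sets depending only on $\xi_e$, such that
each active $E_a$ is measurable with respect to
$\bigvee_r\calP_r\vee\Phi_{\J'_a}$. Put
\[E_a^r:=\big\{\mul(E_a\,|\,\calP_r\vee\Phi_{\J'_a})>1-1/K\big\}\]
if $a$ is active, and $E_a^r:=E_a$ if not. By martingale convergence
we can fix $r$ such that $\sum_a\mul(E_a\setminus E^r_a)<\theta/2$.

For active $a$ we have $\Phi_e^-\leq\Phi_{\J'_a}\leq\Phi_{\I'}$, so
Theorem~\ref{thm:struct} gives
\[\mul(E_a\,|\,\calP_r\vee\Phi_{\J'_a})
=\mul(E_a\,|\,\calP_r\vee\Phi_{\I'}).\]
By the union bound, the conditional probability of $\bigcap_aE_a$
given $\calP_r\vee\Phi_{\I'}$ is positive almost everywhere on
$\bigcap_aE^r_a$. So this last set is null.

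Write $E_a^r=\bigcup_{P\in\calP_r}(P\cap E_{a,P})$ with
$E_{a,P}\in\Phi_{\J_a'}$, taking $E_{a,P}=E_a$ for inactive $a$. Let
$\tilde P:=\{\mul(P\,|\,\Phi_e^-)>0\}$, which contains $P$ up to a
null set. By Theorem~\ref{thm:struct} again,
\[0=\mul\Big(P\cap\bigcap_aE_{a,P}\Big)
=\int_{\bigcap_aE_{a,P}}\mul(P\,|\,\Phi^-_e)\,\dd\mul,\]
so $\tilde P\cap\bigcap_aE_{a,P}$ is null. These $K+1$ sets involve
only faces in $\I'$. The inductive hypothesis gives cylinder sets
$C_P\in\Phi_e^-$ and $C_{a,P}\in\Phi_{\J_a'}$ such that
$C_P\cap\bigcap_aC_{a,P}=\emptyset$ and
\[\mul(\tilde P\setminus C_P)+\sum_a\mul(E_{a,P}\setminus C_{a,P})
<\frac{\theta}{2K|\calP_r|}.\]

Finally put
\[C_a:=\bigcup_P(P\cap C_P\cap C_{a,P})\quad\hbox{if $a$ is active},
\qquad C_a:=\bigcap_PC_{a,P}\quad\hbox{if not}.\]
These are cylinder sets in $\Phi_{\J_a}$, and $\mul(E^r_a\setminus
C_a)<\theta/(2K)$ for each $a$. A point of $P\cap\bigcap_aC_a$ would
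lie in $C_P\cap\bigcap_aC_{a,P}$, so $\bigcap_aC_a=\emptyset$. \qed

Next we turn a small intersection into a null one. This is where the
constant from simplex removal enters.

\begin{prop}\label{prop:small}
If $(\eps,\gamma)$ is admissible and
$\mul(\bigcap_jB_j)\leq2\eps\gamma$, then there are sets
$E_j\in\Phi_{\{j\}}$ with
\[\mul\Big(\bigcap_jE_j\Big)=0\qquad\hbox{and}\qquad
\sum_j\mul(B_j\setminus E_j)\leq3k\eps.\]
\end{prop}

\textbf{Proof}\quad We sample a finite hypergraph from $\mul$.

First choose countable sets $\calK_e\subseteq\calL_e$, with
$a_j\in\calK_{\{j\}}$, having the following property: if
$\zeta_e:=\xi_e|_{\calK_e}$ and $Q$ is a cylinder set depending only
on $\zeta_e$, then $\mul(Q\,|\,\Phi_e^-)$ has a version depending only
on $(\zeta_{e'})_{e'\supsetneq e}$. This can be arranged by treating
the faces in order of increasing size, since each face asks for only
countably many labels to be added to the larger faces. Let $\mu'$ be
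the law of $\zeta=(\zeta_e)_e$ under $\mul$. We regard $B_j$ as a set
of values of $\zeta$.

Let $\kappa_e$ be a regular conditional distribution of $\zeta_e$
given $(\zeta_{e'})_{e'\supsetneq e}$. List the faces in any order in
which each comes after all its proper supersets. The faces preceding
$e$ form an up-set that does not contain $e$. So by
Theorem~\ref{thm:struct}, $\mu'$ is obtained by sampling the $\zeta_e$
in turn from the kernels $\kappa_e$.

Given $N$, go through the faces in such an order, and for every
$w\in[N]^{[k]\setminus e}$ sample
\[Z_{e,w}\sim\kappa_e\big(\,\cdot\,\big|\,
(Z_{e',\,w|_{[k]\setminus e'}})_{e'\supsetneq e}\big),\]
using fresh randomness each time. For every $v\in[N]^k$ the tuple
$Z(v):=(Z_{e,\,v|_{[k]\setminus e}})_e$ has law $\mu'$. If $v$ and
$v'$ differ only in their $j^{\mathrm{th}}$ entries, then $Z(v)$ and
$Z(v')$ share their components with $e\ni j$, and are conditionally
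independent given those components.

Declare $w\in[N]^{[k]\setminus\{j\}}$ to be an edge of type $j$ if the
$a_j$-coordinate of $Z_{\{j\},w}$ is $1$. Then $v$ is a simplex
exactly when $Z(v)\in\bigcap_jB_j$. By Markov's inequality, with
probability at least $1-2\eps$ there are at most $\gamma N^k$
simplices. In that case we destroy them by deleting at most $\eps
N^{k-1}$ edges, chosen by some fixed rule. In the other case we delete
all edges of type $1$. The expected number of deletions is at most
$3\eps N^{k-1}$.

Now let $v$ be uniform in $[N]^k$ and independent of everything else.
Let $I_j$ be the indicator that $v|_{[k]\setminus\{j\}}$ is a deleted
edge, and define $u_j^N\in L^\infty(\mu')$ by
$u_j^N(Z(v))=\sfE(I_j\,|\,Z(v))$. These functions take values in
$[0,1]$ and satisfy
\begin{equation}\label{eq:u}
\sum_ju_j^N\geq1\quad\hbox{a.e. on }\bigcap_jB_j,\qquad\qquad
\sum_j\int u_j^N\,\dd\mu'\leq3\eps.
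\end{equation}
Pass to a subsequence along which each $u^N_j$ converges weakly in
$L^2(\mu')$ to some $u_j$. The limits still take values in $[0,1]$ and
satisfy~(\ref{eq:u}).

We claim that $u_j$ depends only on $(\zeta_e)_{e\ni j}$. Let $g$ be a
bounded function of $\zeta$ whose conditional expectation given these
components is zero. The $N$ variables $g(Z(v))$ obtained by varying
only $v_j$ are then orthogonal, while $I_j$ does not depend on $v_j$.
Hence
\[\Big|\int u_j^Ng\,\dd\mu'\Big|
=\Big|\sfE\Big(I_j\cdot\frac1N\sum_{v_j=1}^Ng(Z(v))\Big)\Big|
\leq\frac{\|g\|_\infty}{\sqrt N}.\]
So $\int u_jg\,\dd\mu'=0$, which proves the claim.

The sets $E_j:=B_j\cap\{u_j<1/k\}$ now have the required properties,
by~(\ref{eq:u}) and Markov's inequality. \qed

It remains to return to the finite cube. The word $x$ is far from
uniform on $R_t$, so we will select a subset of $R_t$ on which it is
exactly uniform.

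\textbf{Proof of Theorem~\ref{thm:const}}\quad Suppose that the
theorem fails. Then for every $m\geq1$ there is a tuple $\bA^m$ in
some $[k]^{n_m}$ with
\begin{equation}\label{eq:contra}
\Leb\{s:\ T_s(\bA^m)>\eps\gamma\}\leq\frac1m,\qquad
\sfE_{R\sim\Bin(1/(m\sqrt{n_m}))}\,\cost(\bA^m,R)>4k\eps.
\end{equation}
Apply Section~\ref{sec:labels} to this sequence, with
$\eta:=\eps\gamma/(4k)$.

\emph{Step 1: a deletion rule.} For fixed $t\geq1$ the law of
$\sigma_t$ is absolutely continuous and independent of $m$. So
Lemma~\ref{lem:count} and~(\ref{eq:contra}) give
\[\mul\Big(\bigcap_jB_j\Big)\leq\eps\gamma+2k\eta\leq2\eps\gamma.\]
By Propositions~\ref{prop:small} and~\ref{prop:inf} there are cylinder
sets $C_j\in\Phi_{\{j\}}$ with empty intersection such that
\[\sum_j\mu^\circ(B_j\setminus C_j)
=\sum_j\mul(B_j\setminus C_j)<3k\eps+\eta,\]
where the equality is Lemma~\ref{lem:marg}.

Fix $t\geq1$ at least as large as the depth of every label appearing
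in $C_1,\ldots,C_k$. For each $m$ and each chain
$\bR=(R_0,\ldots,R_t)$ let
\[D_j(\bR):=\{z\in A^m_j:\ \xi(z)\notin C_j\}.\]
By the definition of $\mu^\circ$, there are infinitely many $m$ for
which
\begin{equation}\label{eq:D}
\sum_j\sfP\big(x\in D_j(\bR)\big)<3k\eps+\eta.
\end{equation}

For any $\bR$, deleting $D_j(\bR)$ from $A^m_j$ for each $j$ destroys
\emph{every} transversal line with wildcards in $R_t$. Indeed, if such
a line $\ell$ survived then $\xi(\ell(j))\in C_j$ for all $j$. The set
$C_j$ involves only labels of faces containing $j$, and on these
$\xi(\ell(j))$ agrees with $\xi(\ell)$, by~(\ref{eq:insens}). So
$\xi(\ell)$ would lie in $\bigcap_jC_j=\emptyset$.

\emph{Step 2: restoring the uniform measure.} Choose $\beta\in(0,1/2]$
so small that the event
\[G:=\{\sigma_tq_t(i)\geq\beta/k\ \hbox{ for all }i\in[k]\}\]
has probability at least $1-\eta$. This event concerns only the
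parameters, so $\beta$ does not depend on $m$. Now fix $m\geq1/\beta$
satisfying~(\ref{eq:D}), and write $n=n_m$ and $\bA=\bA^m$.

Condition on a value of the parameters that lies in $G$. Mark each
coordinate of $R_t$ independently, with probability
$\beta/(k\sigma_tq_t(i))$ if its letter is $i$. Let $R\subseteq R_t$
be the set of marked coordinates and let $y:=x|_{[n]\setminus R}$. For
every letter $i$, the probability that a given coordinate is marked
and has letter $i$ is exactly $\beta/(k\sqrt n)$. Since the
coordinates are i.i.d., this has two consequences.

Firstly, given $\bR$, $R$ and $y$, the word $x|_R$ is uniform. By
Step~1 the sets $D_j(\bR)$ are a legitimate choice of deletions in the
section over $y$. Therefore
\[c(R,y)\leq\sum_j
\sfP\big(x\in D_j(\bR)\,\big|\,\hbox{parameters},\bR,R,y\big).\]

Secondly, the law of $(R,x)$ is within $2k\eta$ of the law under which
$R\sim\Bin(\beta/\sqrt n)$ and $x$ is an independent uniform word. To
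see this, compare single coordinates. The probabilities of the
outcomes `marked with letter $i$' agree. Those of `unmarked with
letter $i$' differ by at most $\rho_0=\eta/\sqrt n$, and under the
second law they are at least $1/(2k)$. So Lemma~\ref{lem:tv} applies.

Let $\bar c:=\sfE_{R\sim\Bin(\beta/\sqrt n)}\,\cost(\bA,R)$. By the
second consequence and~(\ref{eq:sections}), the conditional
expectation of $c(R,y)$ is at least $\bar c-2k\eta$. Integrating over
$G$, and using the first consequence and~(\ref{eq:D}), we obtain
\[\sfP(G)\,\bar c-2k\eta<3k\eps+\eta.\]
Since $\bar c\leq1$ and $\sfP(G)\geq1-\eta$, it follows that $\bar
c<3k\eps+(2k+2)\eta<4k\eps$. As $\beta\geq1/m$, this
contradicts~(\ref{eq:contra}). \qed

\textbf{Proof of Theorem~\ref{thm:main} from
Theorem~\ref{thm:const}}\quad We may assume that $\eps\leq1$. Put
$\eps':=\eps/(4k)$. The simplex removal lemma gives an admissible pair
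$(\eps',\gamma)$, and Theorem~\ref{thm:const} gives a corresponding
$\delta'$. Let $\delta:=\eps'\gamma\delta'\leq\delta'$. If
$T(\bA)\leq\delta$ then Markov's inequality gives $\Leb\{s:\
T_s(\bA)>\eps'\gamma\}\leq\delta'$. So the expected cost is at most
$\eps$ under $\Bin(\delta'/\sqrt n)$, and hence under
$\Bin(\delta/\sqrt n)$. \qed

\section{Optimality}

\textbf{Proof of Theorem~\ref{thm:opt}(a)}\quad The idea is to use a
few coordinates as an address, which selects a small set on which a
parity is computed.

Let $q$ be a prime with $n<q\leq2n$, and regard $[n]$ as a subset of
$\bbZ_q$. Let $I\subseteq[n]$ be a set of $O(\log n)$ coordinates with
$k^{|I|}\geq q^2$. Fix a map from $[k]^I$ onto $\bbZ_q^2$ whose fibres
differ in size by at most one, so that each value has probability at
most $2/q^2$. Let $b:=\lceil\theta\sqrt n/(20k)\rceil$. If the address
$x|_I$ is mapped to $(u,v)$, put
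\[F(x):=\{u+rv:\ 1\leq r\leq b\}\cap([n]\setminus I).\]
Let $M$ be the set of words in which the number of $1$s is within
$2\sqrt n$ of $n/k$. Let $A_1$ consist of the $x\in M$ having an odd
number of $1$s in $F(x)$, let $A_2:=M\setminus A_1$, and let
$A_j:=[k]^n$ for $j\geq3$.

If $\ell$ is transversal then $|W(\ell)|\leq4\sqrt n$, and $W(\ell)$
meets $I\cup F(\ell(1))$. Under a permutation-invariant measure, and
given $\ell(1)$ and $|W(\ell)|$, the set $W(\ell)$ is a uniform subset
of that size of the positions of $1$ in $\ell(1)$. If $\ell(1)\in M$
and $n$ is large, there are at least $n/(2k)$ such positions. So the
transversal lines have mass at most $8k(|I|+b)/\sqrt n$, which is at
most $\theta$ for large $n$.

Now let $C:=1600k/\theta$ and $|R|\geq C\sqrt n$, so that $|R\setminus
I|\geq C\sqrt n/2$ for large $n$. For uniform $(u,v)$ the $b$ points
$u+rv$ are uniform and pairwise independent. By Chebyshev's inequality
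they all miss $R\setminus I$ with probability at most $q/(b|R\setminus
I|)\leq1/20$. Hence $F$ meets $R$ for at least $9/10$ of the
addresses. For each such address choose $i\in F\cap R$, and partition
the words having that address into lines with wildcard set $\{i\}$.

Let $x$ be a uniform word. Given an address of this kind, the number
of $1$s in $F\setminus\{i\}$ is even with probability
$\frac12\big(1+(1-2/k)^{|F|-1}\big)\geq\frac12$. When it is even, the
line through $x$ is transversal provided that the total number of $1$s
in $x$ is within $2\sqrt n-1$ of $n/k$. For large $n$ this proviso
fails with probability at most $1/10$, by Chebyshev's inequality. So a
proportion at least $9/20-1/10>1/3$ of all words is covered by
pairwise disjoint transversal lines with wildcards in $R$. Each of
these lines needs its own deletion, and so $\cost(\bA,R)\geq1/(3k)$.
\qed

\textbf{Proof of Theorem~\ref{thm:opt}(b)}\quad Let $H$ be a
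hypergraph with fewer than $\gamma N^k$ simplices, and identify each
vertex class with $\bbZ_N$. We keep $H$ fixed and let $n\to\infty$.

For a word or line $z$ let $h_i(z)\in\bbZ_N$ be the number of
occurrences of the letter $i$, modulo $N$. For
$w\in\bbZ_N^{[k]\setminus\{j\}}$ let
\[X_j(w):=\{x\in[k]^n:\ h_i(x)=w_i\ \hbox{ for all }i\neq j\},\]
a set of density $N^{1-k}+o(1)$. Let $A_j$ be the union of the sets
$X_j(w)$ over all edges $w$ of type $j$. Since
$h_i(\ell(j))=h_i(\ell)$ for $i\neq j$, a line is transversal exactly
when $h(\ell):=(h_i(\ell))_i$ is a simplex.

Under $\lambda_s$ the Fourier coefficient of $h(\ell)$ at
$r\in\bbZ_N^k$ is
\[\Big(\frac s{\sqrt n}+\Big(1-\frac s{\sqrt n}\Big)
\frac1k\sum_{i=1}^k\exp(2\pi\sqrt{-1}\,r_i/N)\Big)^n.\]
For $r\neq0$ this tends to $0$, uniformly over $s\in[\delta,1]$. So
for large $n$ we have $T_s(\bA)<\gamma$ throughout that interval, and
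the hypothesis applies. Since $|R|\geq\delta\sqrt n/2$ with
probability $1-o(1)$, we can fix a set $R$ of at least this size with
cost at most $\eps+o(1)$. Fix deletions achieving this cost, and let
$\alpha_j(w)$ be the proportion of $X_j(w)$ that is deleted from
$A_j$.

Let $\tau$ be a simplex, and choose $u\in[N]$ with $u\equiv
n-\sum_i\tau_i\pmod N$. Let $\ell$ be a random line whose wildcard set
is a uniform $u$-subset of $R$ and whose other letters are independent
and uniform. The law of $\ell(j)$ has density
$k^u\binom{n_j}{u}/\binom{|R|}{u}$ with respect to the uniform
measure, where $n_j$ is the number of $j$s in $R$. This density tends
to $1$ in probability and has mean $1$, so $\ell(j)$ is within $o(1)$
of uniform.

By the choice of $u$, for each $j$ the event $\{h(\ell)=\tau\}$ is the
same as the event $\{\ell(j)\in X_j(\tau|_{[k]\setminus\{j\}})\}$.
Conditioned on it, $\ell(j)$ is therefore within $o(1)$ of uniform on
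that set. Also $\ell$ is then transversal, so some $\ell(j)$ was
deleted from $A_j$. Hence
\[\sum_j\alpha_j(\tau|_{[k]\setminus\{j\}})\geq1-o(1).\]
For large $n$, deleting from $H$ every edge $w$ of type $j$ with
$\alpha_j(w)\geq1/(k+1)$ thus destroys all simplices. The number of
edges deleted is at most $(k+1)(\eps+o(1))N^{k-1}\leq(k+2)\eps
N^{k-1}$. \qed

\textbf{Remark}\quad The example for part (a) is confined to words in
which the frequency of $1$ is very close to $1/k$. It is negligible
for the equal-slices measure of~\cite{Pol12}, which gives the same
weight to every vector of letter frequencies. We do not know whether a
removal lemma with $R=[n]$ holds for all $k$ when both lines and
deleted words are weighed by that measure. \fin

\parskip 0pt

\end{document}
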